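# A Lamperti-type representation with state-dependent clocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time-change equation $Z_t=x+\sum_k X^k(\int_0^t\beta_k(Z_s)\,ds)$ driven by independent Lévy processes. If the rates $\beta_k$ are positive and have locally Lipschitz gradients, we show that it has exactly one solution for almost every realization of the paths, whatever the Lévy processes. Locally Lipschitz rates suffice for Brownian motions with drift, which solves a problem of Kurtz for positive rates. In general, the smoothness required is set by the asymmetry of the small jumps, and our exponent is optimal. Positivity cannot be dropped, even for Brownian motions and $C^\infty$ rates. At a branching boundary it can: we extend the Lamperti-type representation of continuous-state branching processes with immigration to rates that depend on time and on the population.

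## 1. Introduction

### 1.1. Motivation

Consider a population that changes through $m$ kinds of events. In state $z$, events of kind $k$ occur at speed $\beta_k(z)$, and their effects are read from a compound Poisson process $X^k$. If the *clock* $C^k_t$ records how much of $X^k$ has been used by time $t$, then

$$Z_t=x+\sum_{k=1}^m X^k(C^k_t),\qquad C^k_t=\int_0^t\beta_k(Z_s)\,ds. \tag{1}$$

This equation can be solved one event at a time. For general Lévy processes there is no first event, and the clocks obey an ordinary differential equation whose vector field is as rough as the $X^k$. We ask whether the paths of the $X^k$ still determine $Z$.

Caballero, Pérez Garmendia and Uribe Bravo (2013, Theorem 2) proved that they do for $Z_t=x+X(\int_0^tZ_s\,ds)+Y_t$, where $X$ is a spectrally positive Lévy process and $Y$ is an independent subordinator. The solution is then a continuous-state branching process with immigration (CBI). As a next step they proposed the equation

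$$Z_t=x+X\Big(\int_0^t a(s,Z_s)\,ds\Big)+Y\Big(\int_0^t b(s,Z_s)\,ds\Big). \tag{2}$$

We treat both (1) and (2).

### 1.2. Preliminaries

#### 1.2.1. Lévy processes and rates

Let $X^1,\dots,X^m$ be independent Lévy processes in $\mathbb R^d$, with Lévy measures $\nu_k$ and generators $A_k$. For $p\in[1,2]$ we use the hypothesis

**(H$_p$)** Each $\nu_k$ is the sum of a symmetric Lévy measure and a measure that integrates $1\wedge|z|^p$.

The drifts and Gaussian parts are unrestricted. Hypothesis (H$_2$) always holds. Hypothesis (H$_1$) holds for Brownian motions, symmetric processes, processes of finite variation, and independent sums of these.

For $\gamma\in(0,1]$, the class $\mathscr C^\gamma$ consists of the locally $\gamma$-Hölder functions. For $\gamma\in(1,2]$, it consists of the differentiable functions with gradient in $\mathscr C^{\gamma-1}$. Thus $\mathscr C^1$ means locally Lipschitz.

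#### 1.2.2. Solutions

Put $\beta=(\beta_1,\dots,\beta_m)$ and $\mathbf X(u)=\sum_kX^k(u_k)$ for $u\in[0,\infty)^m$. Clocks are ordered coordinatewise and measured in the maximum norm. A *solution* of (1) is a continuous path $C$ on an interval $[0,\zeta)$ such that

$$C_t=\int_0^t\beta(x+\mathbf X(C_s))\,ds,$$

together with $Z=x+\mathbf X(C)$. No adaptedness is required. A solution is *maximal* if $\zeta=\infty$ or $|C_{\zeta-}|=\infty$. We say that (1) is *uniquely solvable* if there is a maximal solution of which every solution is a restriction. The *Euler scheme* of span $h$ is

$$C^h_t=\int_0^t\beta\big(x+\mathbf X(C^h_{h\lfloor s/h\rfloor})\big)\,ds .$$

#### 1.2.3. Earlier work

Multiparameter time changes were developed by Kurtz (1980); see Ethier and Kurtz (1986, Chapter 6). Equations with a single clock are treated by Krühner and Schnurr (2015) and by Döring, Gonon, Prömel and Reichmann (2018). For paths of finite variation and positive Lipschitz rates, (1) belongs to the deterministic theory of Bressan (1988).

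With several rough clocks, the strongest result we know is that of Caballero, Pérez Garmendia and Uribe Bravo (2017); see also Gabrielli and Teichmann (2014). It represents all affine processes on $\mathbb R_+^m\times\mathbb R^n$. Its proof uses monotonicity: the rates are affine, and each population feeds the others through subordinators. Nonlinear branching and dependent immigration have been constructed from stochastic integral equations by Li, Yang and Zhou (2017) and Li (2019).

Without monotonicity, the question was open even for independent standard Brownian motions $W_k$ and vectors $v_k\in\mathbb R^d$. About the equation

$$Z_t=x+\sum_{k=1}^m W_k\Big(\int_0^t\beta_k(Z_s)\,ds\Big)v_k+\int_0^tF(Z_s)\,ds, \tag{3}$$

Kurtz (2014, Example 3.8 of the arXiv version) writes that "except for $m=1$, no pathwise uniqueness result of any generality is known."

### 1.3. Statement of the results

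Our main result requires neither monotonicity, nor moments, nor nondegeneracy of the noise.

**Theorem 1.** *Assume* (H$_p$), *and let $\beta_k:\mathbb R^d\to(0,\infty)$ be of class $\mathscr C^p$. Almost surely, equation (1) is uniquely solvable for every $x\in\mathbb R^d$. Moreover, almost surely, for every $x$, every $T<\zeta$ and every $\varepsilon>0$,*

$$\sup_{t\le T}|C^h_t-C_t|=O(h^{1/2-\varepsilon})\qquad\text{as }h\to0 .$$

The statement is local. It applies to rates that are positive and $\mathscr C^p$ on an open set, for as long as $Z$ stays in a compact subset. This covers multitype branching with smooth interactions of any sign, until some type approaches extinction.

**Corollary 1.** *If the $\beta_k$ are positive and locally Lipschitz and $F$ is locally Lipschitz, then almost surely (3) has a unique solution up to explosion, for every $x$.*

Unique solvability turns (1) into a representation of a Markov process. The next proposition is essentially in Kurtz (1980), and we include a short proof. Let $\mathscr F_u$ be the completed $\sigma$-field generated by the processes $X^k$ stopped at $u_k$.

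**Proposition 1.** *Let $\beta\ge0$ be continuous on a closed set $E\subset\mathbb R^d$. Suppose that, for each $x\in E$, equation (1) is almost surely uniquely solvable among $E$-valued solutions. Then:*

1. *$\{t<\zeta,\ C_t\le u\}\in\mathscr F_u$ for all $t$ and $u$.*
2. *$Z$, sent to a cemetery at time $\zeta$, is a homogeneous Markov process.*
3. *For $f\in C_c^\infty(\mathbb R^d)$, the process $f(Z_t)-\int_0^t\sum_k\beta_k(Z_s)A_kf(Z_s)\,ds$ is a martingale when stopped at $T_n=\inf\{t:|C_t|\ge n\}$.*

A branching rate vanishes at zero, and immigration may restart the population from there. Our second theorem covers this boundary.

**Theorem 2.** *Let $X$ be a spectrally positive Lévy process and $Y$ an independent subordinator. Let $a(t,z)=z^\rho a_0(t,z)$, where $a_0$ and $b$ are strictly positive and locally Lipschitz on $[0,\infty)^2$. Assume that $\rho\ge1$, or that $\rho>0$ and $Y$ is strictly increasing.*

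*For each $x\ge0$, equation (2) is almost surely uniquely solvable among nonnegative paths. The process $(t,Z_t)$ is Markov, and it solves the martingale problem for $\partial_t+aA_X+bA_Y$ in the sense of Proposition 1.*

The CBI representation is the case $a(t,z)=z$, $b=1$. Killed Lévy processes are included by sending $Z$ to infinity when a clock reaches the corresponding killing time.

By analogy with Itô equations, one might expect uniqueness for all nonnegative Lipschitz rates. This is false, for two separate reasons.

**Theorem 3.**

1. *Let $p\in[1,2]$ and $0<\gamma<p$. For some $d$ and $m$, there are Lévy processes satisfying* (H$_p$) *and rates $\beta_k:\mathbb R^d\to[1,2]$ of class $\mathscr C^\gamma$ such that (1), with $x=0$, almost surely has more than one solution.*
2. *There are $\beta_0,\beta_1:\mathbb R^3\to[0,\infty)$, bounded together with their derivatives of every order, such that*
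$$Z_t=\Big(t,\ W_0\big(\textstyle\int_0^t\beta_0(Z_s)\,ds\big),\ W_1\big(\int_0^t\beta_1(Z_s)\,ds\big)\Big)$$
*almost surely has more than one solution. Pathwise uniqueness fails even among jointly compatible solutions in the sense of Kurtz (2014).*

In part 2 the functions $\sqrt{\beta_i}$ are Lipschitz, so the corresponding Itô equation has a unique strong solution. Part 1 shows that the exponent of Theorem 1 is optimal under (H$_p$). We do not determine the optimal exponent for each individual family of processes. In particular, we leave open whether Hölder rates suffice for nondegenerate Brownian noise.

The proof of Theorem 1 approximates the $X^k$ by compound Poisson processes. The flow of the clocks is then polygonal, and its derivative is a product of explicit matrices. An energy estimate bounds the moments of this product uniformly in the approximation. The last step, from a Hölder flow to uniqueness among all solutions, adapts an argument of van Kampen (1937), as used by Shaposhnikov (2014) to reprove the theorem of Davie (2007).

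Section 2 contains the deterministic arguments. Section 3 proves Theorem 1 and Corollary 1, Section 4 proves Proposition 1 and Theorem 2, and Section 5 proves Theorem 3. The letter $K$ denotes constants that may change from line to line.

## 2. The time-change equation as an initial value problem

### 2.1. Existence and localization

**Lemma 1.** *Suppose that $\beta$ is continuous and*

$$0<\underline\beta\le\beta_k\le\overline\beta<\infty\qquad\text{for all }k. \tag{4}$$

*Then (1) has a solution on $[0,\infty)$ for any càdlàg driving paths.*

*Proof.* The Euler polygons are uniformly Lipschitz, so a sequence of them with $h\to0$ converges locally uniformly to some $C$. Each $C^k$ is strictly increasing. Hence, for almost every $s$, each $X^k$ is continuous at $C^k_s$. Dominated convergence shows that $C$ is a solution. ∎

While the clocks stay in a box $[0,n]^m$, the path $Z$ stays in a bounded set. It therefore suffices to prove existence and uniqueness for a sequence of modified rates that agree with $\beta$ on growing balls. For each $n$, all but finitely many of the resulting solutions agree until they leave the box, and they fit together into a maximal solution. The Euler estimate localizes in the same way.

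### 2.2. Polygonal flows

Assume (4), and suppose that each driving path is constant between consecutive points of a locally finite set of *ticks*. A *wall* is a hyperplane $\{u_k=r\}$, where $r$ is a tick of the $k$th path. The field $\beta(x+\mathbf X(u))$ is constant between walls. From each $u$ there is a unique polygonal trajectory $t\mapsto\varphi_t(u)$, and $\varphi_{t+s}=\varphi_t\circ\varphi_s$.

**Lemma 2.** *The map $\varphi_t$ is locally Lipschitz. Suppose that the trajectory from $u$ meets the walls one at a time, and none at times $0$ or $t$. Then $D\varphi_t(u)=S_N\cdots S_1$, with one factor for each wall crossed, in order of crossing. A crossing by clock $k$ that moves the state $x+\mathbf X$ from $y$ to $y+z$ contributes*

$$S_k(y,z)=I+\frac{(\beta(y+z)-\beta(y))\,e_k^{\mathsf T}}{\beta_k(y)} .$$

These are the saltation matrices of piecewise smooth dynamics; see di Bernardo et al. (2008).

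*Proof.* Trajectories starting from $u$ and $v$ in a bounded set meet at most $N_0$ walls by time $t$. A given wall separates the two trajectories during one time interval. The length of this interval is at most $1/\underline\beta$ times their distance when it begins. Outside these intervals their velocities agree.

List the intervals by starting time, and let $D_i$ be the distance at the start of the $i$th. Then $D_i\le|u-v|+K\sum_{l<i}D_l$. The distance therefore never exceeds $(1+K)^{N_0}|u-v|$.

Under the stated condition, nearby trajectories cross the same walls in the same order. A trajectory displaced by $\delta$ reaches a wall of clock $k$ earlier by $\delta_k/\beta_k(y)$. Its displacement after the crossing is thus $S_k(y,z)\delta$. ∎

### 2.3. A branching clock and an immigration clock

We compare solutions through the inverse of the branching clock, following Caballero, Pérez Garmendia and Uribe Bravo (2013). Here the immigration clock is also unknown and must be estimated at the same time.

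**Lemma 3.** *Let $a,b$ be as in Theorem 2, with any $\rho>0$. Let $f,g$ be càdlàg, with $g$ nondecreasing. Assume that $f(0)+g(0)>0$ or that $g$ is strictly increasing. Then any two solutions of*

$$\dot u=a(t,z),\qquad \dot v=b(t,z),\qquad z=f(u)+g(v)\ge0,\qquad u_0=v_0=0,$$

*agree near $t=0$.*

*Proof.* Near time $0$ the values of $z$ are bounded, so we may treat $a_0$ and $b$ as Lipschitz and bounded above and away from zero. If $f(0)+g(0)>0$, then $z>0$ near time $0$. If $g$ is strictly increasing, $u$ cannot be constant on an interval, since $z$ would there be both zero and strictly increasing. In both cases $u$ is strictly increasing near $0$.

Take $r=u\in[0,r_1]$ as the independent variable. Write $t,v,z,a$ for the resulting functions of $r$, and use tildes for the second solution. As measures on $[0,r_1]$,

$$dr=a\,dt=\tilde a\,d\tilde t,\qquad dv=b(t,z)\,dt .$$

Also $z-\tilde z=g(v)-g(\tilde v)$. Let $\|\cdot\|$ be the supremum norm on $[0,r_1]$, and put

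$$\eta=|t-\tilde t|+|z-\tilde z|,\qquad \mathcal I=\int_0^{r_1}\eta\,(dt+d\tilde t),\qquad V=\|v-\tilde v\| .$$

Since $dt\le K\,dv$ and $g$ is nondecreasing,

$$\int_0^{r_1}|z-\tilde z|\,dt\le K\int_0^{v(r_1)}\big[g(s+V)-g((s-V)^+)\big]ds\le 2KV\big[g(v(r_1)+V)-g(0)\big].$$

The same argument applies to $d\tilde t$. By right-continuity of $g$,

$$\mathcal I\le o(1)\,\big(\|t-\tilde t\|+V\big)\qquad\text{as }r_1\to0. \tag{5}$$

Next, let $B(t)=\int_0^tb(s,0)\,ds$, $w=v-B(t)$ and $\psi=b(t,z)-b(t,0)$. Then $|\psi|\le Kz$ and $|\psi-\tilde\psi|\le K\eta$. We have $z>0$ for Lebesgue-almost every $r$, and $dw=\psi\,dt=(\psi/a)\,dr$.

Where $0<\tilde z\le z$, we have $|\tilde a/a-1|\le K\eta+K(z-\tilde z)/z$. Hence

$$\Big|\frac\psi a-\frac{\tilde\psi}{\tilde a}\Big|\le\frac{|\psi-\tilde\psi|}{a}+\frac{|\tilde\psi|}{\tilde a}\Big|\frac{\tilde a}{a}-1\Big|\le K\eta\Big(\frac1a+\frac1{\tilde a}\Big).$$

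By symmetry the final bound also holds where $0<z\le\tilde z$. Integrating gives $\|w-\tilde w\|\le K\mathcal I$.

Now consider the open set where $B(t)-B(\tilde t)>\|w-\tilde w\|$. There $v>\tilde v$, so $z\ge\tilde z$, and $z>0$ under either assumption. It follows that $\tilde a\le(1+K\eta)a$. Dividing $a\,dt=\tilde a\,d\tilde t$ by $a>0$ gives $dt\le(1+K\eta)\,d\tilde t$ on this set. Off the set, and in particular at the left endpoints of its components, $t-\tilde t\le K\|w-\tilde w\|$.

Therefore $t-\tilde t\le K\mathcal I$ everywhere, and by symmetry $\|t-\tilde t\|\le K\mathcal I$. Since $v=w+B(t)$, also $V\le K\mathcal I$. With (5), this gives $t=\tilde t$ and $v=\tilde v$ for small $r_1$. ∎

## 3. Stability of the flow of clocks

We make two reductions. First, by Section 2.1 we may assume that $\beta$ is periodic, positive and of class $\mathscr C^p$. Then (4) holds, and $\beta$ is a function on a torus $\mathbb T$.

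Second, by (H$_p$) and independent marking of the jumps, each $X^k$ is a sum of two independent Lévy processes of the following types:

- **(S)** symmetric;
- **(A)** without Gaussian part, and with a Lévy measure that integrates $1\wedge|z|^p$.

Giving both summands the rate $\beta_k$ changes neither the solutions nor the Euler scheme. We relabel, and assume that each $X^k$ is of type (S) or (A).

All auxiliary randomness is placed on a second factor of the probability space. The conclusion of Theorem 1 involves only the original paths, so Fubini's theorem transfers it back.

### 3.1. Poisson approximation

Let $N^{k,n}$ be independent Poisson processes of rate $n$, and put

$$X^{k,n}(r)=X^k(N^{k,n}_r/n).$$

This is a compound Poisson process with jump measure $\mu_k=n\,\mathbb P(X^k_{1/n}\in\cdot)$. Its ticks are the jump times of $N^{k,n}$. In type (S), $\mu_k$ is symmetric. With $K$ independent of $n$,

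$$\int 1\wedge|z|^2\,\mu_k(dz)\le K, \tag{6}$$

and, in type (A),

$$\sup_y\Big|\int\big(\beta(y\pm z)-\beta(y)\big)\mu_k(dz)\Big|\le K. \tag{7}$$

Indeed, for $f\in C_b^2$,

$$\int\big(f(y+z)-f(y)\big)\mu_k(dz)=n\int_0^{1/n}\mathbb E\,A_kf(y+X^k_s)\,ds .$$

Taking $f(z)=1-e^{-|z|^2}$ and $y=0$ gives (6). In type (A), Taylor's formula bounds $\|A_kf\|_\infty$ by a multiple of the global $\mathscr C^p$ norm of $f$. Applying this to mollifications of $\beta$, for $X^k$ and for $-X^k$, gives (7).

Let $\varphi^{n,x}_t$ be the polygonal flow driven by the $X^{k,n}$, and fix its starting point $u$. By lack of memory, the state along the trajectory is a Markov chain. Clock $k$ moves it from $y$ to $y+z$ at rate $\beta_k(y)\mu_k(dz)$. For fixed $x,u,t$, the condition of Lemma 2 holds almost surely. So $D\varphi^{n,x}_t(u)$ is the product $J_t$ of the matrices $S_k(y,z)$ along the chain. Write $\mathbb E_y$ for the expectation when the chain starts at $y$.

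### 3.2. An energy estimate

**Lemma 4.** *For each even integer $q\ge 2$ and each $T$,*

$$\sup_n\ \sup_{t\le T}\ \int_{\mathbb T}\mathbb E_y|J_t|^q\,dy<\infty .$$

*Proof.* Let $M_t(y)=\mathbb E_y[J_t^{\otimes q}]$, where $\otimes$ is the Kronecker product. For fixed $n$ it is bounded on $[0,T]\times\mathbb T$, because the factors are bounded and their number is dominated by a Poisson variable. Its entries include $\mathbb E_y[(J_t)_{ij}^q]$. It therefore suffices to bound its norm $\|M_t\|$ in $L^2(\mathbb T)$, where matrices carry the Frobenius inner product.

Conditioning on the first jump gives $\partial_tM_t=\sum_kG_kM_t$, where $G_k$ is the bounded operator

$$G_kM(y)=\int\beta_k(y)\big[M(y+z)S_k(y,z)^{\otimes q}-M(y)\big]\mu_k(dz).$$

Since $M_0$ is the identity, Gronwall's lemma reduces the problem to proving

$$\langle M,G_kM\rangle\le K\|M\|^2,\qquad\text{with }K\text{ independent of }n. \tag{8}$$

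Write $M=M(y)$, $M'=M(y+z)$, $\Delta M=M'-M$ and $\Delta\beta=\beta(y+z)-\beta(y)$. Expanding the tensor power gives

$$\beta_k(y)S_k(y,z)^{\otimes q}=\beta_k(y)I+\Lambda(\Delta\beta)+O(|\Delta\beta|^2).$$

Here $\Lambda(v)$ is the sum of the $q$ products $I\otimes\dots\otimes ve_k^{\mathsf T}\otimes\dots\otimes I$. It is linear in $v$ and does not depend on $y$. The integrand of $\langle M,G_kM\rangle$ is therefore

$$\tfrac12\beta_k(y)\big(|M'|^2-|M|^2\big)-\tfrac12\beta_k(y)|\Delta M|^2+M\cdot\big(M\Lambda(\Delta\beta)\big)+O\big(|M||\Delta M||\Delta\beta|+|M||M'||\Delta\beta|^2\big).$$

Let $\iint$ denote integration against $dy\,\mu_k(dz)$, and put $\mathcal E=\iint|\Delta M|^2$. Since $\beta$ is bounded and Lipschitz, (6) gives

$$\iint\big(|M|^2+|M'|^2\big)|\Delta\beta|^2\le K\|M\|^2. \tag{9}$$

Translate $y$ in the term containing $|M'|^2$, and apply the Cauchy–Schwarz inequality and (9) to the error terms. This yields

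$$\langle M,G_kM\rangle\le-\tfrac12\underline\beta\,\mathcal E+K\|M\|\mathcal E^{1/2}+K\|M\|^2+R,$$

where

$$R=\iint\Big[\tfrac12|M|^2\big(\beta_k(y-z)-\beta_k(y)\big)+M\cdot\big(M\Lambda(\Delta\beta)\big)\Big].$$

In type (A), integrate first in $z$. By (7) and the linearity of $\Lambda$, we get $|R|\le K\|M\|^2$.

In type (S), replace $z$ by $-z$ in the first term. Then $R=\iint Q(M)\cdot\Delta\beta$ for a fixed $\mathbb R^m$-valued quadratic form $Q$. The map $(y,z)\mapsto(y+z,-z)$ preserves the measure, exchanges $M$ and $M'$, and changes the sign of $\Delta\beta$. Hence, by (9),

$$R=\tfrac12\iint\big(Q(M)-Q(M')\big)\cdot\Delta\beta\le K\iint\big(|M|+|M'|\big)|\Delta M||\Delta\beta|\le K\|M\|\mathcal E^{1/2}.$$

In both cases, Young's inequality absorbs the terms in $\mathcal E^{1/2}$ and gives (8). ∎

### 3.3. Uniqueness

Call $c$ an *$h$-approximate solution* from $x$ if

$$c_t=\int_0^t\beta(x+\mathbf X(\hat c_s))\,ds$$

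for some measurable $\hat c$ with values in $[0,\infty)^m$ and $|\hat c_s-c_s|\le\overline\beta h$. Every solution has this property, and so does every Euler polygon of span at most $h$.

*Proof of Theorem 1.* Existence is Lemma 1. Fix an integer $T$ and $\varepsilon>0$. We prove that almost surely, for all small $h\in\{2^{-j}:j\ge1\}$ and all $x$, any two $h$-approximate solutions from $x$ differ by at most $h^{1/2-\varepsilon}$ on $[0,T]$. This implies both uniqueness and the Euler estimate.

Let $q>m$ be even, and put

$$\theta=1-m/q,\qquad L=\overline\beta T,\qquad \mathcal B=[0,L]^m,\qquad n=h^{-4}.$$

Let $\omega_k(j)$ be the minimum of $1$ and the oscillation of $X^k$ on the set of $r\ge0$ with $|r-jh|\le(2\overline\beta+2)h$. Almost surely, for all small dyadic $h$,

$$\max_k\sup_{r\le L}|N^{k,n}_r/n-r|\le h, \tag{10}$$

$$\sum_{0\le i\le T/h}\int_{\mathbb T}\int_{\mathcal B}|D\varphi^{n,x}_{ih}(u)|^q\,du\,dx\le h^{-2}, \tag{11}$$

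$$\sum_k\sum_{0\le j\le L/h}\omega_k(j)^\theta\le h^{\theta/2-1-1/q}. \tag{12}$$

Each of these follows from the Borel–Cantelli lemma:

- Inequality (10) fails with probability at most $Kh^2$, by Doob's inequality.
- In (11), the chain starts at $x+\sum_kX^{k,n}(u_k)$, which is independent of the later increments. By translation invariance of $dx$ and Lemma 4, the left side has mean at most $K/h$.
- Separating the jumps larger than $1$ and using Doob's inequality gives $\mathbb E\,\omega_k(j)^2\le Kh$. So the left side of (12) has mean at most $Kh^{\theta/2-1}$.

Now fix any $x$. By (11), there is $x'$ with $|x-x'|\le h$ such that $\varphi=\varphi^{n,x'}$ satisfies $\int_{\mathcal B}|D\varphi_{ih}|^q\,du\le Kh^{-2-d}$ for all $i\le T/h$. The maps $\varphi_{ih}$ are Lipschitz on $\mathcal B$ by Lemma 2, so Morrey's inequality gives

$$|\varphi_{ih}(u)-\varphi_{ih}(v)|\le Kh^{-(2+d)/q}|u-v|^\theta,\qquad u,v\in \mathcal B. \tag{13}$$

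Let $c$ be an $h$-approximate solution from $x$, and put $j_k(i)=\lfloor c^k_{ih}/h\rfloor$. For $i<T/h$, compare $c_{ih+s}$ with $\varphi_s(c_{ih})$ on $0\le s\le h$. By (10), both velocities are computed from values of $X^k$ in the window that defines $\omega_k(j_k(i))$. Therefore

$$|c_{(i+1)h}-\varphi_h(c_{ih})|\le Kh\Big(h+\sum_k\omega_k(j_k(i))\Big). \tag{14}$$

By (4), each $j_k$ takes any given value at most $1+1/\underline\beta$ times. For $lh\le T$, the flow property and (12)–(14) give

$$
\begin{aligned}
|c_{lh}-\varphi_{lh}(0)|&\le\sum_{i<l}\big|\varphi_{(l-i-1)h}(c_{(i+1)h})-\varphi_{(l-i-1)h}(\varphi_h(c_{ih}))\big|\\
&\le Kh^{\theta-(2+d)/q}\big(h^{\theta-1}+h^{\theta/2-1-1/q}\big)\\
&\le Kh^{3\theta/2-1-(3+d)/q}.
\end{aligned}
$$

The last exponent tends to $1/2$ as $q\to\infty$, so we may choose $q$ to make it exceed $1/2-\varepsilon$. The point $\varphi_{lh}(0)$ does not depend on $c$, and $c$ moves by at most $\overline\beta h$ between grid times. This proves the claim. ∎

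*Proof of Corollary 1.* Represent the drift by the deterministic Lévy processes $re_i$ and $-re_i$, with respective rates $1+|F|+F_i$ and $1+|F|$. Then apply Theorem 1 with $p=1$. ∎

## 4. Markov processes as Lamperti transforms

### 4.1. Measurability and the generator

*Proof of Proposition 1.* A path $c$ with $c_t\le u$ solves (1) on $[0,t]$ if and only if it solves the equation driven by the $X^k$ stopped at $u_k$. By uniqueness, $\{t<\zeta,\ C_t\le u\}$ is, up to a null set, the event that such a path exists for the stopped processes. This event is the projection of a Borel set, so it is universally measurable and belongs to $\mathscr F_u$. This proves part 1. The same argument applies to $C_{t\wedge T_n}$, and it shows that $Z$ is a universally measurable function of $x$ and the driving paths.

For a random point $\sigma$ with $\{\sigma\le u\}\in\mathscr F_u$ for all $u$, let $\mathscr F_\sigma$ consist of the events $H$ such that $H\cap\{\sigma\le u\}\in\mathscr F_u$ for all $u$. Round the coordinates of $\sigma$ up to a dyadic grid and use right-continuity. This shows that, on $\{|\sigma|<\infty\}$, the processes $X^k(\sigma_k+\cdot)-X^k(\sigma_k)$ are independent of $\mathscr F_\sigma$ and have the joint law of the $X^k$. For $\sigma=C_t$, they drive the equation solved by $Z_{t+\cdot}$ from $Z_t$. Uniqueness gives part 2.

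Write $\mathbb Ee^{i\xi\cdot X^k(r)}=e^{-r\psi_k(\xi)}$, and put

$$\mathcal N(u)=\exp\Big(i\xi\cdot\mathbf X(u)+\sum_ku_k\psi_k(\xi)\Big).$$

The preceding paragraph gives $\mathcal N(\sigma)=\mathbb E[\mathcal N(n,\dots,n)\mid\mathscr F_\sigma]$ for $\sigma=C_{t\wedge T_n}$. So $\mathcal N(C_{t\wedge T_n})$ is a bounded martingale. Integration by parts shows that

$$e^{i\xi\cdot Z_t}+\int_0^t\sum_k\beta_k(Z_s)\psi_k(\xi)e^{i\xi\cdot Z_s}\,ds,$$

stopped at $T_n$, is a martingale. It is bounded by $K(1+|\xi|^2)$, so Fourier inversion gives part 3. ∎

### 4.2. Branching with state-dependent immigration

Denote the two clocks in (2) by $u$ and $v$. With the convention $X(0-)=0$, put

$$Z_t=x+X(u_t)+Y(v_t),\qquad Z^-_t=x+X(u_t-)+Y(v_t)\le Z_t .$$

A subordinator that is not strictly increasing is compound Poisson or zero. In that case we need the following lemma.

**Lemma 5.** *Let $Y$ be compound Poisson or zero, let $\rho\ge1$, and fix $x\ge0$. Almost surely, the following holds for every pair $(u,v)$ of locally Lipschitz nondecreasing functions starting at zero with $Z\ge0$ and, locally, $\dot u\le KZ^\rho$. If $Z^-_t\le0$, then $X$ is continuous at $u_t$, and $u$ stays constant after $t$ for as long as $Y\circ v$ does.*

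*Proof.* Suppose first that $X$ is a subordinator. Then $Z_t^-\le0$ forces $x=0$ and $Y(v_t)=0$. Almost surely $X(r)/r$ is bounded near $0$ (Bertoin 1996, Proposition III.8). So $\dot u\le Ku$ locally while $Y\circ v=0$, and $u$ vanishes throughout that period.

Otherwise, let $\tau_\ell=\inf\{r:X(r)<-\ell\}$. Then $\tau_0=0$ and $\tau$ is a possibly killed subordinator (Bertoin 1996, Theorem VII.1). The range of $x+Y$ is countable and independent of $X$. Hence almost surely $\tau_{\ell-}=\tau_\ell$ at every point $\ell$ of that range.

Take $\ell=x+Y(v_t)$. Nonnegativity of $Z$ gives $u_s\le\tau_\ell$ whenever $x+Y(v_s)\le\ell$. The inequality $Z_t^-\le0$ gives $u_t\ge\tau_{\ell-}$. Thus $u_t=\tau_\ell$, and $u$ cannot increase while $Y\circ v$ is constant. Finally, $X$ is continuous at $\tau_\ell$ because it has no negative jumps. ∎

*Proof of Theorem 2. Uniqueness.* Suppose that two solutions agree up to time $t_0$. If $Z_{t_0}>0$ or $Y$ is strictly increasing, Lemma 3 applied to the shifted paths and rates shows that they agree a little longer. Otherwise $Z_{t_0}=0$, and $Y\circ v$ is constant just after $t_0$. By Lemma 5, both solutions then have constant $u$, $Z=0$ and $\dot v=b(t,0)$ just after $t_0$. So there is no last time of agreement.

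*Existence.* Localize by replacing $(t,z)$ with $(t\wedge R,z^+\wedge R)$ in $a$ and $b$. Regard time as a third clock. Lemma 1 gives a solution for the rates $a+\varepsilon$ and $b$. Along a sequence $\varepsilon\to0$, the clocks converge locally uniformly to a Lipschitz pair $(u,v)$, with $v$ strictly increasing.

For almost every $t$, the path $Y$ is continuous at $v_t$, so the limit points of the approximating populations lie in $\{Z_t^-,Z_t\}$. By Fatou's lemma, for almost every $t$,

$$\dot u_t\text{ lies between }a(t,Z_t^-)\text{ and }a(t,Z_t),\qquad \dot v_t\text{ lies between }b(t,Z_t^-)\text{ and }b(t,Z_t). \tag{15}$$

We claim that $Z^-\ge0$. If $Z_t^-<0$, then $u_t>0$, and $x+X(r)+Y(v_t)<0$ for $r$ in some interval $(u_t-\delta,u_t)$. Whenever $u_s$ lies in that interval, we have $Z_s^-\le Z_s<0$. By (15), $\dot u_s=0$ for almost every such $s$. Then $u$ cannot cross the interval, which is a contradiction.

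It remains to show that $Z^-=Z$ almost everywhere. If not, $u$ equals one of the countably many jump times of $X$ throughout a time interval. There $\dot u=0$ and $Z>Z^-\ge0$, so (15) forces $Z^-=0$ almost everywhere on the interval. This is impossible if $Y$ is strictly increasing, and it contradicts Lemma 5 otherwise. Hence $(u,v)$ is a nonnegative solution.

The argument applies from every initial time. Proposition 1, applied to $(t,Z_t)$ in $E=[0,\infty)^2$, completes the proof. ∎

## 5. Examples of nonuniqueness

Both examples pass a discrepancy from one clock to another through time windows that accumulate at zero, a device that goes back to Tsirelson (1975). Fix a smooth $\phi\ge0$ with integral $1$ and compact support in $(1,2)$. Put

$$\phi_n(t)=2^n\phi(2^nt),\qquad I_n=(2^{-n},2^{-n+1}).$$

The function $\phi_n$ is supported in $I_n$, and $I_{n+1}$ precedes $I_n$.

### 5.1. Insufficient smoothness

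*Proof of Theorem 3, part 1.* For $p=1$, take $X^1(r)=r$, $X^2(r)=-r$, $\beta_1(z)=1+(1\wedge|z|^\gamma)$ and $\beta_2=1$. The equation is $\dot Z=1\wedge|Z|^\gamma$, which has several solutions from $0$.

For $p>1$ we may assume $\gamma>1$. Choose $\alpha$, $\lambda$ and an integer $d\ge2$ such that

$$\gamma<\alpha<p,\qquad 1<\lambda<\alpha/\gamma,\qquad \lambda^d(2-\alpha)>2 .$$

Let $\varepsilon_n=2^{-\lceil\lambda^n\rceil}$ for $n\ge n_0$, where $n_0$ is large. Note that $\varepsilon_l/\varepsilon_n$ is an integer when $l\le n$. The coordinates $1,\dots,d$, and the clocks attached to them, are indexed modulo $d$.

*The processes.* Let $P_n$ be independent Poisson processes of rates $\varepsilon_n^{-\alpha}$, and put

$$\Xi^i(r)=\sum_{n\equiv i}\varepsilon_n\big(P_n(r)-\varepsilon_n^{-\alpha}r\big).$$

Since $\sum\varepsilon_n^{p-\alpha}<\infty$, these are Lévy processes satisfying (H$_p$). Let $\tilde\Xi$ be an independent copy of $\Xi=(\Xi^1,\dots,\Xi^d)$. We work in $\mathbb R^{1+d}$, with coordinates $(t,z_1,\dots,z_d)$. The driving processes are $(r,-\tilde\Xi(r))$, run at rate $1$, and $X^i=\Xi^ie_i$ for $1\le i\le d$.

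*The rates.* Put

$$V_n=\sum_{n_0\le l\le n,\ l\equiv n}\varepsilon_l^{1-\alpha},\qquad q_n=\frac{\varepsilon_n}{2V_n}\le\varepsilon_n^\alpha .$$

Then $q_n>q_{n+d}$. Let $\chi:\mathbb R\to[0,1]$ be smooth and $1$-periodic, equal to $0$ within $1/8$ of $\mathbb Z$ and to $1$ within $1/8$ of $\mathbb Z+\frac12$. Define

$$\beta_i(t,z)=1+\sum_{n\equiv i}(q_n-q_{n+d})\,\phi_{n+1}(t)\,\chi(z_{i+1}/\varepsilon_{n+1}).$$

The $n$th term has $\mathscr C^\gamma$ norm

$$O(2^n\varepsilon_n^\alpha\varepsilon_{n+1}^{-\gamma})=O\big(2^{\,n-(\alpha-\lambda\gamma)\lambda^n}\big),$$

which is summable. For large $n_0$, the rates are thus of class $\mathscr C^\gamma$ and take values in $[1,2]$.

*Two solutions.* For $\sigma\in\{0,1\}$, consider the deterministic clocks

$$C^i_t=t+\sigma\sum_{n\equiv i}(q_n-q_{n+d})\int_0^t\phi_{n+1}(s)\,ds .$$

For $t\in I_n$ the sum telescopes, and $C^n_t=t+\sigma q_n$. During $I_n$, only $\beta_{n-1}$ can differ from $1$, and it reads the coordinate

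$$Z^n_t=\Xi^n(t+\sigma q_n)-\tilde\Xi^n(t).$$

The jumps of levels $l\le n$ are multiples of $\varepsilon_n$. Their compensators contribute $-\sigma V_nq_n=-\sigma\varepsilon_n/2$. Hence

$$Z^n_t\equiv-\sigma\varepsilon_n/2+R_n(t)\pmod{\varepsilon_n},$$

where $R_n$ collects the compensated levels $l\ge n+d$. By Doob's inequality, for either value of $\sigma$,

$$\mathbb P\Big(\sup_{I_n}|R_n|>\varepsilon_n/8\Big)\le K\varepsilon_{n+d}^{2-\alpha}\varepsilon_n^{-2}.$$

This is summable by the choice of $d$. Almost surely, then, $\chi(Z_t^n/\varepsilon_n)=\sigma$ on $I_n$ for all large $n$. So both families of clocks solve (1) on an initial interval. They differ arbitrarily close to time $0$, and Lemma 1 extends each to $[0,\infty)$. ∎

### 5.2. Vanishing rates

*Proof of Theorem 3, part 2.* Brownian motions, clocks and the last two coordinates are now indexed modulo $2$. Let $\delta_n=2^{-n^2}$ for $n\ge1$. Let $g:\mathbb R\to[1,3]$ be smooth with bounded derivatives, with $g(z)=2+z$ for $|z|\le1/2$. Define

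$$\beta_i(t,z)=\sum_{n\equiv i}\delta_n\,\phi_n(t)\,g(z_{i+1}).$$

These functions are bounded together with all their derivatives. During $I_n$, clock $n$ runs and clock $n+1$ is frozen. If $s_n$ is the value of clock $n$ at the end of $I_n$, the equation reads

$$s_n=s_{n+2}+\delta_n\,g\big(W_{n+1}(s_{n+1})\big). \tag{16}$$

*Two approximations.* Fix $N$, and solve (16) for $n<N$ from two sets of initial values:

$$s_{N+1}=\tilde s_{N+1}=\delta_{N+1},\qquad s_N=\delta_N,\qquad\tilde s_N=2\delta_N .$$

Let $C^{(N)}$ and $\tilde C^{(N)}$ be the corresponding pairs of clocks, held constant until the end of $I_N$. By induction, $s_n,\tilde s_n\in[\delta_n,4\delta_n]$. Put $\Delta_n=s_n-\tilde s_n$.

Let $H_l$ be the event that $|W_0|,|W_1|\le1/2$ on $[0,4\delta_l]$. On $H_l$, for $l\le n<N$,

$$\Delta_n=\Delta_{n+2}+\delta_n\big(W_{n+1}(s_{n+1})-W_{n+1}(\tilde s_{n+1})\big). \tag{17}$$

The variables $s_{n+1}$, $\tilde s_{n+1}$ and $\Delta_{n+2}$ are determined by $W_n$ and by $W_{n+1}$ on $[0,4\delta_{n+3}]$. Moreover, $s_{n+1},\tilde s_{n+1}\ge\delta_{n+1}\ge4\delta_{n+3}$. Given this information, the right side of (17) is therefore Gaussian with variance $\delta_n^2|\Delta_{n+1}|$. It follows that

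$$\mathbb P\big(H_l,\ |\Delta_{n+1}|\ge\delta_{n+1}^4,\ |\Delta_n|<\delta_n^4\big)\le\frac{\delta_n^4}{\delta_n\delta_{n+1}^2}=2^{-n^2+4n+2}.$$

Since $|\Delta_N|\ge\delta_N^4$, we obtain, for all $N>l$,

$$\mathbb P\big(|\Delta_l|\ge\delta_l^4\big)\ge1-\eta_l,\qquad\text{where }\ \eta_l=\mathbb P(H_l^c)+\sum_{n\ge l}2^{-n^2+4n+2}\longrightarrow0. \tag{18}$$

*Two solutions.* With probability at least $1-\eta_l$, the event in (18) occurs for infinitely many $N$. The clocks are uniformly Lipschitz and the vector field is continuous. Along a subsequence of those $N$, the two approximations therefore converge to two different solutions. Letting $l\to\infty$ proves the first assertion.

*Compatibility.* Take a weak limit point $(W,C,\tilde C)$ of $(W,C^{(N)},\tilde C^{(N)})$. Both $C$ and $\tilde C$ are solutions. By (18) and the portmanteau theorem, they differ almost surely.

Let $f$ be continuous on $[0,\infty)^2$ and vanish outside the box $[0,u]$. Then $f(C_t^{(N)})$ and $f(\tilde C^{(N)}_t)$ are functions of the $W_k$ stopped at $u_k$. All such variables, together with the stopped paths, are independent of the increments $W_k(u_k+\cdot)-W_k(u_k)$. This independence passes to the weak limit.

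Now approximate indicators of boxes from outside, and use the continuity of $W$. We find that the increments after $u$ are jointly independent of the stopped paths and of all the events $\{C_t\le r\}$ and $\{\tilde C_t\le r\}$ with $r\le u$. This gives joint compatibility. ∎
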